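\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\def\cO{\mathcal O}\def\cR{\mathcal R}\def\cT{\mathcal T}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\fE{\mathfrak E}
\def\fm{\mathfrak m}\def\fa{\mathfrak a}\def\fb{\mathfrak b}
\def\bA{\mathbb A}\def\bP{\mathbb P}\def\bQ{\mathbb Q}\def\bZ{\mathbb Z}
\def\Gm{\mathbb G_m}

\title{Compactifications of moduli of varieties with marked points}
\author{Claude}
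\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The moduli space of stable pointed curves has a well-known analogue in higher dimension, in which the marked points are replaced by divisors. We construct an analogue in which they remain points. It is a proper Deligne--Mumford stack with projective coarse moduli space. It parametrizes semi-log canonical varieties with $n$ distinct smooth marked points, obtained from KSBA stable varieties by attaching trees of bubbles. The construction applies to every projective locally stable family, and for a smooth variety it gives the Fulton--MacPherson space. It rests on a canonical degeneration of an arbitrary semi-log canonical singularity to a semi-log canonical cone.
\end{abstract}

\maketitle

\section{Introduction}

When a pointed curve degenerates, its marked points can be kept smooth and distinct by inserting rational components, and there is exactly one stable way to do so. This gives the compact moduli space $\overline{\mathrm M}_{g,n}$ \cite{Knu83}. In higher dimension, the theory of Koll\'ar, Shepherd-Barron and Alexeev (KSBA) compactifies moduli of varieties with marked \emph{divisors}, and the limits have semi-log canonical (slc) singularities \cite{Kol23}.

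Marked \emph{points} have been treated in special situations: on a smooth variety \cite{FM94}, in a smooth family \cite{Pan95}, in normal crossings degenerations \cite{Mok25}, and on projective spaces up to automorphisms \cite{GP91,GR17,ST22,GS26}. Schaffler and Tevelev, who work out the case of $\bP^2$, point out that there is no general theory \cite[\S1]{ST22}. The underlying question is this: what is the limit of a pointed variety when marked points run into an arbitrary slc singularity?

We answer it in every dimension $d\ge2$, over an algebraically closed field $\Bbbk$ of characteristic zero. The limits are the \emph{stable trees} of Definition~\ref{tree} below.

\begin{theorem}\label{ksba}
Let $\overline{\mathcal M}_{d,\gamma}$ be the reduced moduli stack of KSBA stable varieties of dimension $d$ and volume $\gamma$. Stable $n$-pointed trees over these varieties form a proper Deligne--Mumford stack $\overline{\mathcal M}_{d,\gamma,n}$ with an $S_n$-action and a projective coarse moduli space. Stable varieties with $n$ distinct smooth marked points form an open substack. The universal family is flat with slc fibers, and it is smooth along $n$ disjoint sections.
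\end{theorem}

Fulton and MacPherson separate colliding points inside the tangent space. At a singular point the tangent cone is a poor substitute: it is already non-reduced for the $E_8$ singularity. We use a different cone.

\begin{definition}\label{canfil}
Let $x$ be a point of an slc variety $X$, with maximal ideal $\fm$. Write $A(\nu)$ for the log discrepancy of a divisorial valuation $\nu$ centered at $x$, and let $c=\min A(\nu)/\nu(\fm)$ be the log canonical threshold of $\fm$. The \emph{canonical filtration} is
\[
F^\lambda=\{f\in\cO_X\mid \nu(f)\ge\lambda\,\nu(\fm)\text{ for all $\nu$ attaining the minimum}\},\qquad\lambda\in\bQ .
\]
Let $G$ be its associated graded ring. We call $C=\Spec G$ the \emph{canonical cone}. The \emph{type} of $x$ is $\tau=(-c,\vol,r)$, where
\[
\vol=\lim_{\lambda\to\infty}\frac{d!}{\lambda^d}\dim\cO_X/F^\lambda
\]
and $r$ is the least common denominator of the degrees occurring in $G$. Types are ordered lexicographically.
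\end{definition}

Recall that a flat morphism with slc fibers over a reduced base is \emph{locally stable} if its relative canonical divisor is $\bQ$-Cartier.

\begin{theorem}\label{cone}
\begin{enumerate}
\item The ring $G$ is finitely generated, the cone $C$ is slc, and the degeneration of $X$ to $C$ is locally stable.
\item The type is upper semicontinuous along any section of a locally stable family. If the base is a smooth curve and the type is constant, then the canonical filtrations form a flat family.
\item The set of types in dimension $d$ is well-ordered. A point has the least type if and only if it is smooth.
\end{enumerate}
\end{theorem}

Marked points that approach $x$ are separated inside a deformation of $C$.

\begin{definition}\label{bubble}
Multiply the degrees of $G$ by $r$. A \emph{bubble} at $x$ is a nonnegatively graded flat $\Bbbk[v]$-algebra $B$, where $\deg v=1$, with an isomorphism $B/vB\cong G$, such that the canonical divisor of $\Spec B$ is $\bQ$-Cartier. Thus $\Proj B$ is the union of the divisor $\Proj G$ and the affine slc variety $B^\circ=\Spec B/(v-1)$.

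An \emph{$I$-pointed bubble} also has points $p_i\in B^\circ$, $i\in I$, which need not be smooth or distinct. Isomorphisms preserve the points, induce the identity on $G$, and may rescale $v$. A pointed bubble is \emph{trivial} if it is isomorphic to $G[v]$ with all points at the vertex of $C$, and \emph{stable} otherwise. To \emph{attach} a bubble is to glue $\Proj B$ to the weighted blow up $\Proj\bigoplus_{k\ge0}F^{k/r}$ of $X$ along $\Proj G$.
\end{definition}

\begin{definition}\label{tree}
A \emph{cluster} of $x_1,\ldots,x_n\in X$ is a marked point $x$ together with the set $I=\{i\mid x_i=x\}$. It is \emph{simple} if $|I|=1$ and $x$ is smooth. A \emph{stable $n$-pointed tree} over $X$ consists of points $x_1,\ldots,x_n\in X$, a stable $I$-pointed bubble at each non-simple cluster $(x,I)$, a stable pointed bubble at each non-simple cluster of these bubbles, and so on, until all remaining clusters are simple. Attaching the bubbles gives the \emph{variety of the tree}, which maps to $X$ and has $n$ distinct smooth marked points.
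\end{definition}

We will see that this recursion always stops. Theorem~\ref{ksba} is a special case of our main result.

\begin{theorem}\label{main}
Let $X\to S$ be a projective locally stable family of relative dimension $d$ over a reduced Deligne--Mumford stack of finite type. There is a reduced Deligne--Mumford stack $X[n]$, proper over $S$, with the following properties.
\begin{enumerate}
\item It represents families of stable $n$-pointed trees over reduced $S$-schemes (Definition~\ref{family}). The varieties of the trees form a projective locally stable family $Y\to X[n]$, which is smooth along $n$ disjoint sections.
\item The morphism from $X[n]$ to the fiber power $X^n_S$ is $S_n$-equivariant and has a relatively ample line bundle. It is an isomorphism over the locus of distinct smooth points.
\item For $b\in S$, the pointed variety of a stable tree has finitely many automorphisms over $X_b$. Together with its map to $X_b$, it determines the tree up to finitely many choices.
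\item If $S$ is a point and $X$ is smooth, then $X[n]$ is the Fulton--MacPherson space.
\end{enumerate}
\end{theorem}

Properness is a stable reduction theorem for pointed varieties. After a ramified base change, a one-parameter family acquires a unique stable tree as its limit, and the proof computes this limit by a sequence of weighted blow ups.

\begin{example}
The canonical cone of an ordinary double point of a surface is its tangent cone $\{q=0\}\subseteq\bA^3$. The stable $1$-pointed bubbles are the quadrics $\{q+\ell=0\}$, with $\ell$ a nonzero linear form, marked at the origin. They are parametrized by $\bP^2$. The smooth ones occur as limits of points on smoothings of the surface. So the locus of distinct smooth points need not be dense in $X[n]$, and for a compactification in the strict sense one takes its closure. The singularity $x^2+y^3+z^5=0$ is its own canonical cone, with $c=1/6$ and weights $(5/2,5/3,1)$. Both cones are identified by Proposition~\ref{criterion}.
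\end{example}

Theorem~\ref{main} assumes no positivity of the canonical class. Combined with the projective frames of Gerritzen and Piwek \cite{GP91}, it applies to embedded varieties of any Kodaira dimension. Fix a polynomial $\chi$ of degree $d$ and integers $n\ge \ell+2$. Let $\mathbf B_{\chi,n}$ be the reduced moduli space of smooth subvarieties $V\subseteq\bP^\ell$ with Hilbert polynomial $\chi$, marked by $n$ points in general linear position, up to projective equivalence.

\begin{theorem}\label{embedded}
Over $\mathbb C$, the space $\mathbf B_{\chi,n}$ has an $S_n$-equivariant compactification by a Deligne--Mumford stack with projective coarse moduli space. The universal family extends to a locally stable family which is smooth along $n$ disjoint sections. For any $\ell+2$ labels, the map $V\to\bP^\ell$ sending the corresponding points to the standard frame extends to a morphism on the whole family.
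\end{theorem}

\begin{remark}
Several ideas here come from earlier work. Klt singularities degenerate to cones via Koll\'ar components \cite{Xu14}, and canonically via normalized volumes \cite{XZ25}; Theorem~\ref{cone} uses a different filtration and covers all slc singularities. Bubbles are deformations of negative weight in the sense of Pinkham \cite{Pin74}. The way we find limits follows Langton \cite{Lan75}, and the surface $uv=s$ is used as in \cite{AHH23}.

Bubbles also arise as rescaled limits of K\"ahler--Einstein metrics \cite{Sun23}. De Borbon and Spotti proposed moduli spaces of such bubble trees \cite{dBS23}, Odaka constructed bubbles algebraically for one-parameter families of pointed klt singularities \cite{Oda24}, and Tazoe studied the case of K3 surfaces \cite{Taz25}. Our bubbles are defined differently, and we make no claim about metrics. Bubble trees of slc surfaces appear in Jiang's work on KSBA spaces \cite{Jia26}.
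\end{remark}

Theorem~\ref{cone} is proved in \S\S\ref{s:cone}--\ref{s:families}. In \S\S\ref{s:exp}--\ref{s:arc} we study families with a single bubble, and in \S\ref{s:tree} we iterate to obtain $X[n]$. In \S\ref{s:proj} we prove Theorem~\ref{embedded}, and we extend the smoothness theorem of \cite{ST22} for Mustafin joins from $\bP^2$ to $\bP^d$.

\tableofcontents

\section{The canonical cone of an slc singularity}\label{s:cone}

We use the terminology of \cite{Kol13,Kol23}. Varieties may be reducible. A \emph{valuation} on $X$ is a nonnegative rational multiple of a divisorial valuation on a component of the normalization, with a center on $X$. Log discrepancies include the conductor. The following results are used without proof.

\begin{itemize}
\item[(K1)] Let $Z$ be demi-normal and flat over a smooth curve $T$, and let $K_Z+\Gamma$ be $\bQ$-Cartier. Assume that $\Gamma\ge0$ contains no component and no codimension one singular point of a fiber $Z_0$. Then $(Z,Z_0+\Gamma)$ is slc near $Z_0$ if and only if $(Z_0,\Gamma|_{Z_0})$ is slc. If $Z\to T$ is locally stable, then all sheaves $\omega^{[m]}_{Z/T}$ commute with base change \cite[2.3, 2.79]{Kol23}.
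\item[(K2)] A flat projective family over a reduced base is locally stable if its pullbacks to smooth curves are \cite[3.1, 3.2]{Kol23}.
\item[(K3)] If $(Z,\Gamma)$ is slc, $D$ is a $\bZ$-divisor with $0\le D\le\Gamma$, and the scheme point $z$ is not an lc center, then $\operatorname{depth}_z\cO_Z(-D)\ge\min\{3,\operatorname{codim}z\}$ \cite[7.20]{Kol13}.
\item[(K4)] Let $Z$ be demi-normal and $K_Z+\Gamma$ be $\bQ$-Cartier, where $\Gamma$ has coefficients in $[0,1]$ and no component in the singular locus. Then there is a projective birational morphism $\pi\colon Z'\to Z$, an isomorphism over codimension one points, with reduced exceptional divisor $E$, such that $(Z',\pi_*^{-1}\Gamma+E)$ is slc with $\pi$-ample log canonical divisor \cite[Corollary~1.2]{OX12}.
\end{itemize}
We also apply (K1) to pairs with ideals, by replacing an ideal with an average of general members.

We need the canonical filtration for a single variety and for the total space of a family. So let $(X,\Delta,\fb)$ be one of the following:
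\begin{itemize}
\item[(A)] $X$ is slc, $\Delta=0$, and $\fb$ is the ideal of a point $x$;
\item[(B)] $X\to T$ is locally stable over a smooth curve, $\Delta=X_0$, and $\fb$ is the ideal of a section through $x\in X_0$.
\end{itemize}
Shrink $X$ to an affine neighborhood of $x$ on which $\omega_X^{[m]}(m\Delta)$ has a generator $\theta$. Define $c$ and the canonical filtration as in Definition~\ref{canfil}, using log discrepancies of $(X,\Delta)$ and all valuations with $\nu(\fb)>0$. In case (B), after shrinking, $c$ is the threshold of $(X_0,x)$ by (K1).

By a \emph{filtration} we mean a decreasing multiplicative family of ideals $F^\lambda$, $\lambda\in\frac1r\bZ$, with $F^0=\cO_X\ne F^{1/r}$ and $\fb\subseteq F^1$, whose Rees algebra is finitely generated. Put
\[
\cT=\Spec\bigoplus_{\lambda\in\frac1r\bZ}F^\lambda u^{-r\lambda},\qquad C=\{u=0\},\qquad\fa=u^{-r}\fb\,\cO_\cT .
\]
Then $\cT\setminus C=X\times\Gm$. Let $\Delta_\cT$ be the closure of $\Delta\times\Gm$, and let $\cT^\circ$ be the open set where some element of positive degree $\lambda$ does not vanish.

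\begin{proposition}\label{criterion}
The canonical filtration is a filtration in this sense, and it satisfies the following conditions with $c'=c$.
\begin{itemize}
\item[(G1)] $\cT$ is $S_2$ and $C$ is reduced.
\item[(G2)] The form $u^{-mrc'}\theta\,(du/u)^m$ generates $\omega_\cT^{[m]}(m\Delta_\cT+mC)$.
\item[(G3)] The pair $(\cT^\circ,\Delta_\cT+C+\fa^{c'+\epsilon})$ is slc for some $\epsilon>0$.
\end{itemize}
Conversely, if a filtration satisfies these conditions for some $c'\ge0$, then it is canonical, $c'=c$, and $(\cT,\Delta_\cT+C)$ is slc.
\end{proposition}

\begin{proof}
The $\Gm$-invariant valuations on $X\times\bA^1$ are
\[
\nu_b\Big(\sum f_ju^j\Big)=\min_j\{\nu(f_j)+jb/r\},
\]
where $\nu$ is a valuation on $X$ and $b\in\bQ_{\ge0}$. The log discrepancy of $\nu_b$ with respect to $\theta(du/u)^m$ is $A(\nu)$; see \cite[\S4]{BHJ17}. Put $\nu(F)=\min_{\lambda>0}\nu(F^\lambda)/\lambda$, so that $\nu(F)\le\nu(\fb)$. Then $\nu_b$ has a center on $\cT$ if and only if $b\le\nu(F)$, and on $\cT^\circ$ if and only if $b=\nu(F)$.

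Assume (G1) and (G2). Then $\cT$ is demi-normal, and the log discrepancy of $\nu_b$ for $(\cT,\Delta_\cT+C+\fa^e)$ is
\begin{equation}\label{discrep}
A(\nu)-c'b-e\,(\nu(\fb)-b).
\end{equation}
By equivariant resolution it suffices to test invariant valuations. So (G3) is equivalent to
\begin{equation}\label{ineq}
A(\nu)-c'\nu(\fb)\ge\epsilon\,(\nu(\fb)-\nu(F))\quad\text{for all }\nu .
\end{equation}

We prove the converse first. By \eqref{ineq}, we have $A(\nu)\ge c'\nu(\fb)$, and equality forces $\nu(F)=\nu(\fb)$. The components of $C$ give valuations $(\nu_i)_1$, and $F^\lambda=\bigcap_i\{\nu_i\ge\lambda\}$ by (G1). These components meet $\cT^\circ$ and have log discrepancy zero. Hence $A(\nu_i)=c'$ by \eqref{discrep}, and $\nu_i(\fb)=1$ by (G3). It follows that $c'=c$ and that the $\nu_i$ attain the minimum, so $F$ contains the canonical filtration. The opposite inclusion holds because $\nu(F)=\nu(\fb)$ for every minimizer. Finally, \eqref{discrep} is nonnegative for $e=0$ and $b\le\nu(F)$, so $(\cT,\Delta_\cT+C)$ is slc.

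It remains to construct a filtration satisfying (G1)--(G3). Fix a log resolution of $\fb$ and of the normalization of $(X,\Delta)$. Let $D$ be the average of the divisors of more than $c+1$ general elements of $\fb$. Apply (K4) to $\Gamma=\Delta+(c+\epsilon)D$, obtaining $\pi\colon X'\to X$. There are exceptional divisors $E_i$, since $(X,\Gamma)$ is not slc.

The normalization of $X'$ is the relative log canonical model of the fixed resolution, with boundary consisting of the strict transforms of $\Gamma$ and the conductor, and the reduced exceptional divisor. So the $E_i$ belong to a finite set independent of $\epsilon$. By the negativity lemma, $A(E_i)<(c+\epsilon)m_i$, where $m_i=\ord_{E_i}(\fb)$. For small $\epsilon$ this forces $A(E_i)=cm_i$ and $m_i>0$. With $M=\sum m_iE_i$ we obtain
\[
K_{X'}+\pi_*^{-1}\Gamma+E=\pi^*(K_X+\Gamma)-\epsilon M ,
\]
so $-M$ is $\bQ$-Cartier and $\pi$-ample.

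Put $\nu_i=\ord_{E_i}/m_i$ and $F^\lambda=\bigcap_i\{\nu_i\ge\lambda\}$. By ampleness, $F$ is finitely generated, $\nu(F)=\nu(M)$, and the jumps of $F$ lie in $\frac1r\bZ$ exactly when all $m_i$ divide $r$. The ideal $(u)$ is the intersection of the primes $\{(\nu_i)_1>0\}$, and ampleness shows that there are no inclusions among them. So $C$ is reduced and its components give the valuations $(\nu_i)_1$. The Rees algebra is the intersection of their valuation rings with the $S_2$ ring $\cO_X[u^{\pm1}]$, which proves (G1). Condition (G2) follows from $A(\nu_i)=c$. Since the pair on $X'$ is slc,
\[
A(\nu)-(c+\epsilon)\nu(D)+\epsilon\nu(M)\ge0 .
\]
As $\nu(D)\ge\nu(\fb)$, this gives \eqref{ineq}.
\end{proof}

In case (A), Proposition~\ref{criterion} and (K1) prove Theorem~\ref{cone}(1). They also show that $\omega_C^{[m]}$ has a generator of degree $mc$, and that
\begin{equation}\label{punctured}
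\big(C\setminus\{0\},\,(G_1)^{c+\epsilon}\big)\ \text{ is slc},
\end{equation}
where $(G_1)$ is the ideal generated by the elements of degree $\lambda=1$.

\begin{corollary}\label{rigid}
The canonical filtration at the vertex of $C$ is $G_{\ge\lambda}$, and the vertex has the same type as $x$. Every derivation of $G$ of negative degree which preserves $G_{>0}$ is zero.
\end{corollary}

\begin{proof}
For the filtration $G_{\ge\lambda}$ we have $\cT\cong C\times\bA^1$ and $\fa\supseteq(G_1)$. So (G1)--(G3) hold with the same $c$, which proves the first claim. A derivation $\xi$ as in the statement is locally nilpotent, and $\exp\xi$ is an automorphism of $C$ fixing the vertex. It must preserve the canonical filtration, so $\xi=0$.
\end{proof}

\section{Canonical cones in families}\label{s:families}

Let $X\to T$ be locally stable, with a section defined by an ideal $\fb$. A filtration on $X$ is \emph{flat} if $F^{1/r}=\fb$ and all $\cO_X/F^\lambda$ are flat over $T$.

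\begin{lemma}\label{open}
\begin{itemize}
\item[(a)] There is a surjection $T'\to T$ of finite type over which the canonical filtrations of the fibers form a flat filtration of locally constant type. In particular, the type is a constructible function.
\item[(b)] Given a flat filtration, the set of points where it restricts to the canonical filtration is open, and the type is locally constant on this set.
\end{itemize}
\end{lemma}

\begin{proof}
The canonical filtration of a geometric generic fiber is finitely generated, so it spreads out to a flat filtration. Conditions (G1)--(G3) spread out together with a log resolution. Noetherian induction gives (a).

By (a), the set in (b) is constructible. So we may assume that $T$ is a smooth curve and that the filtration is canonical over $0\in T$. Then $\cT$ is flat over $T\times\bA^1$, with slc fiber $C_0$ over the origin. The locus where the fibers are not demi-normal is closed, $\Gm$-invariant, contained in $C$, and disjoint from $C_0$. It is therefore empty after shrinking $T$. This gives (G1) for nearby fibers.

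Let $\theta$ generate $\omega^{[m]}_{X/T}$. The divisor of $u^{-mrc}\theta$, as a form relative to $T\times\bA^1$, is supported on $C$. Every component of $C$ contains a component of $C_0$, along which $\cT\to T\times\bA^1$ is generically smooth. Restricting to the fiber over $0\in T$ shows that all multiplicities vanish. This gives (G2).

By (K1), the non-slc locus of $(\cT^\circ,C+\fa^{c+\epsilon})$ misses the fiber over $0$. It is closed and invariant in $C\cap\cT^\circ$, whose quotient by $\Gm$ is projective over $T$. So it is empty after shrinking $T$, and (G3) holds for general fibers. Now apply Proposition~\ref{criterion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cone}(2)]
By Lemma~\ref{open}(a), we may assume that we are in case (B). Let $t\in T$ be general. By (K1) we have $c_t\ge c_0$, and there is nothing more to prove unless $c_t=c_0$. Assume this, and let $\cF$ be the canonical filtration of $(X,X_0,\fb)$. Some minimizer has the whole section as its center, so $\cF^\lambda\subseteq\fb$ for $\lambda>0$. The restriction of $\cF$ to $X_t$ satisfies (G1)--(G3), so it is the canonical filtration $F_t$.

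We claim that the image of $\cF$ in $\cO_{X_0}$ is the canonical filtration $F_0$. The spectrum of the Rees algebra of this image is $\Delta_\cT$. Since $(\cT,\Delta_\cT+C)$ is slc and $C$ is Cartier, the pair $(\cT,\Delta_\cT)$ has no lc center in $C$. Apply (K3) to the first two terms of
\[
0\to\cO_\cT(-\Delta_\cT)\to\cO_\cT\to\cO_{\Delta_\cT}\to0 .
\]
We find that $\Delta_\cT$ is $S_2$ along $C$. Elsewhere it equals $X_0\times\Gm$.

On the normalization of $\Delta_\cT$, adjunction shows that the different plus $\dv(u)$ has coefficients at most $1$. So along each component of $\dv(u)$ the different vanishes and $u$ has order one. Hence $\cT$ and $\Delta_\cT$ are regular at the generic points of $\Delta_\cT\cap C$ \cite[\S4.1]{Kol13}, and this intersection is reduced. Thus the image filtration satisfies (G1). It satisfies (G2) and (G3) by adjunction, and the claim follows.

Let $F'$ be the flat limit of the filtrations $F_t$. It is multiplicative, has the same colengths as $F_t$, and contains $F_0$ by the claim. So $\vol_t\le\vol_0$. Suppose that $F'\ne F_0$. We show that the inequality is strict, as in Rees's theorem on multiplicities. Choose $f\in F'^{\lambda}$ of order $\mu<\lambda$ for $F_0$. The graded ring $G$ of $F_0$ is reduced, so the initial form of $f$ lies outside some minimal prime $\mathfrak p$. Since $f^k\cO_{X_0}\subseteq F'^{k\lambda}$, we have
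\[
\dim F'^{k\lambda}/F_0^{k\lambda}\ge\dim(G/\mathfrak p)_{<k(\lambda-\mu)} .
\]
The right side grows like $k^d$, so $\vol_t<\vol_0$.

If instead $F'=F_0$, then the finite $\cO_T$-modules $\cO_X/\cF^\lambda$ have constant fiber dimension near $0$. So $\cF$ is flat, and $r$ is constant as well.
\end{proof}

For the last part we use three boundedness theorems. Fix the dimension and a finite set of coefficients. Then log canonical thresholds satisfy the ascending chain condition, and volumes of projective lc pairs satisfy the descending chain condition (DCC) \cite[Theorems~1.1 and~1.3]{HMX14}. Moreover, let $(Z,\Gamma)$ be a projective lc pair with $K_Z+\Gamma\sim_\bQ0$, and let $H\ge0$ be an ample integral divisor of bounded volume containing no lc center. Then $(Z,\Gamma+\eta H)$ is lc for a uniform $\eta>0$ \cite[Theorem~1.7]{Bir23}.

\begin{proof}[Proof of Theorem~\ref{cone}(3)]
If $c\ge d$, then the divisors of $d$ general elements of $\fm$ form an slc pair on $X$. Applying (K1) repeatedly shows that their intersection is reduced at $x$. So $x$ is smooth and $c=d$. This proves the second claim.

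The number $c/(d+1)$ is the threshold of a sum of $d+1$ general Cartier divisors through $x$. By the ascending chain condition, $c$ is eventually constant in any descending sequence of types. It suffices to show that, for fixed $c$, the volumes below a given bound satisfy the DCC.

Let $Z$ be the normalization of a component of $\Proj G[v]$, where $\deg v=1/r$. Choose general $h,h_0,\ldots,h_d\in G_1$. Let $\Gamma$ be the sum of the conductor, the reduced divisor at infinity, and the closure of $\frac c{d+1}\sum\dv(h_j)$. Its coefficients lie in a fixed finite set. Let $H=\{h=v^r\}$. This is an ample integral divisor, and $\vol$ is the sum of the numbers $H^d$ over all components.

A power of the generator of $\omega_C^{[m]}$, divided by a power of $h_0\cdots h_d$, is a $\Gm$-invariant form. It has a logarithmic pole at infinity, and it shows that $K_Z+\Gamma\sim_\bQ0$. For an invariant form, the log discrepancy of an invariant valuation depends only on its restriction to invariant rational functions. Since $\Proj G$ is proper, every such restriction comes from an invariant valuation centered on $C\setminus\{0\}$. Hence $(Z,\Gamma)$ is lc by \eqref{punctured}.

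An lc center contained in $H$ is invariant, so it lies in $\{h=v=0\}$. It would give an lc center of $(C\setminus\{0\},\frac c{d+1}\sum\dv(h_j))$ inside $\{h=0\}$. This is impossible, because by \eqref{punctured} we can add $\epsilon\dv(h)$ and keep the pair slc.

So $(Z,\Gamma+\eta H)$ is lc for a uniform rational $\eta>0$, and its volume $\eta^dH^d$ lies in a DCC set. Finite sums of positive numbers from a DCC set again satisfy the DCC.
\end{proof}

\section{Expansions: general theory}\label{s:exp}

Let $X\to S$ be a projective locally stable family with sections $\sigma_1,\ldots,\sigma_n$, and choose $m$ such that $\omega^{[m]}_{X/S}$ is invertible. We take $S$ to be a reduced scheme of finite type. All constructions commute with \'etale base change, so they apply to Deligne--Mumford stacks.

Fix a nonempty set of labels $I$ and a type $\tau=(-c,\vol,r)$. Let $S_{I,\tau}$ be the set where the sections $\sigma_i$, $i\in I$, meet at a point of type $\tau$. From now on we multiply degrees by $r$, so that filtrations are indexed by $\bZ$.

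Given an $S$-scheme $T$ and a function $s$ on $T$, put
\[
\Lambda=\cO_T[u,v]/(uv-s),\qquad\deg u=-1,\quad\deg v=1 .
\]

\begin{definition}\label{expansion}
An \emph{expansion} over $(T,s)$ is a finitely presented $\bZ$-graded algebra $\cR$ over $\cO_{X_T}\otimes\Lambda$, with graded $\Lambda$-algebra maps $\tilde\sigma_i\colon\cR\to\Lambda$ extending $\sigma_i$ for $i\in I$, such that:
\begin{enumerate}
\item $\cR$ is flat over $\Lambda$, and $\cR_{\le0}=\cO_{X_T}[u]$;
\item over every geometric point with $s=0$, the algebra $\cR/v$ is the Rees algebra of the canonical filtration of a point of type $\tau$.
\end{enumerate}
The \emph{expanded family} is $Y=\Proj\cR_{\ge0}$.
\end{definition}

Where $s$ is invertible, $\cR=\cO_{X_T}[u^{\pm1}]$ and $Y=X_T$. Over a point with $s=0$, flatness gives
\[
\cR=(\cR/v)\times_G(\cR/u).
\]
Here $B=\cR/u$ satisfies Definition~\ref{bubble}, except possibly for the $\bQ$-Cartier condition; we call it a \emph{prebubble}. The maps $\tilde\sigma_i$ force the $\sigma_i$ to pass through the point $x$ in (2), and they amount to points of $B^\circ$. The fiber of $Y$ is obtained by attaching $B$.

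Conversely, a flat family of canonical filtrations of type $\tau$ and a flat family of pointed prebubbles give an expansion with $s=0$, by the same fiber product. In general, $Y$ is flat and projective over $T$, the $\tilde\sigma_i$ are sections of $Y$, and $Y\to X_T$ is an isomorphism away from the points $x$ over $\{s=0\}$.

\begin{lemma}\label{algebraic}
Expansions form an algebraic stack $\fE$ of finite type over $S\times\bA^1$.
\end{lemma}

\begin{proof}
An expansion presented in degrees $|k|\le k_0$ is determined by its truncation. This consists of the $T$-flat coherent sheaves $\cR_k$, $|k|\le k_0$, and finitely many structure maps. Truncations form an algebraic stack, locally of finite type, because flat coherent sheaves on a projective family do.

Over this stack, consider the algebra with the generators and relations given by the truncation. Its flatness over $T$ is represented by a locally closed decomposition: by Serre vanishing, it suffices to flatten finitely many sheaves on its $\Proj$ and finitely many graded pieces. Having the given truncation and the prescribed nonpositive part is then an open condition. Flatness over $\Lambda$ is open, because the non-flat locus in $\Spec\cR$ is closed and invariant, and so has closed image in $X_T$ and in $T$. Condition (2) is open by Lemma~\ref{open}(b). Being presented in degrees $|k|\le k_0$ is open in flat families by Nakayama's lemma. So $\fE$ is an increasing union of algebraic open substacks.

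It remains to check quasi-compactness. The locus $s\ne0$ is $S\times\Gm$. By Lemma~\ref{open}(a), the rings $G$ that occur form a bounded family. Generators and relations of $G$ lift to any prebubble, and the lifted relations have boundedly many coefficients. So a scheme of finite type also covers the locus $s=0$.
\end{proof}

\begin{lemma}\label{qgor}
The set $\fE^+\subseteq\fE$ where either $s\ne0$ or $B$ is a bubble is closed. Over $\fE^+$, with its reduced structure, the expanded family is locally stable.
\end{lemma}

\begin{proof}
Since $\omega_C^{[m]}$ is trivial, (K1) shows that $B$ is a bubble if and only if $\omega^{[m]}_{\Spec B}$ is invertible. So $\fE^+$ is constructible. By (K2), it suffices to consider an expansion over a smooth curve $T$ whose general point lies in $\fE^+$, near a point $0$ with $s(0)=0$.

Work near $x$, where $\omega^{[m]}_{X_T/T}$ has a generator $\theta$. Put $Z=\Spec\cR$ and $W=\Spec\Lambda$. The morphism $Z\to W$ is flat with demi-normal fibers. We claim that $\theta'=u^{-mrc}\theta$ extends to a generator of $\omega^{[m]}_{Z/W}$. We use that every component of the special prebubble $\Spec B$ contains a point $\xi\in C$ at which $Z\to W$ is smooth.

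Suppose first that $s$ has finite order $e$ at $0$. The divisor of $\theta'$ is supported on $\Spec B$. Near $\xi$ it is $a\cdot\Spec B=\frac ae\dv(u)$ for some integer $a$. Restricting to the $u$-axis of $W$ and using (G2) gives $a=0$, which proves the claim.

Now suppose that $s=0$ identically. Then $Z$ is the union of $\{v=0\}$ and $\{u=0\}$. On the first part $\theta'$ is a generator, by the proof of Lemma~\ref{open}. Over a punctured neighborhood of $0\in T$, its restriction to $\{u=v=0\}$ lifts by (K1) to a homogeneous generator $\theta''$ on the second part. The divisor of $\theta''$ is supported on the fiber over $0$. Restricting to $\{u=v=0\}$ near each $\xi$ shows that it is zero. So $\theta'$ and $\theta''$ glue to a generator.

The claim shows that the special prebubble is a bubble. Since $\omega_{W/T}$ is trivial, so is $\omega^{[m]}_{Z/T}$. The fiber $Z_0$ is glued from the slc pairs $(\cT,C)$ and $(\Spec B,C)$. Hence $Z\to T$ is locally stable.

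The scheme $Y$ is covered by the charts $\{y=1\}/\mu_w$, where $y\in\cR_w$ and $w>0$. The map $\{y=1\}\times\Gm\to Z$ is \'etale, so $\{y=1\}$ is locally stable over $T$. The group $\mu_w$ acts freely away from $\{u=v=0\}$, and acts on $u,v$ by opposite characters. So the fibers of the quotient are demi-normal, and the quotient map is crepant. Taking the norm of a generator shows that $K_{Y/T}$ is $\bQ$-Cartier. Thus $Y\to T$ is locally stable.
\end{proof}

Next we show that a stable bubble improves the configuration. Define the \emph{complexity} of a cluster $(x,I)$ of type $\tau$ to be $(|I|,\tau)$, ordered lexicographically. By Theorem~\ref{cone}(3), complexities are well-ordered, and the least one belongs exactly to simple clusters.

\begin{lemma}\label{drop}
Every cluster of a stable $I$-pointed bubble at a point of type $\tau$ has complexity less than $(|I|,\tau)$.
\end{lemma}

\begin{proof}
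We may assume that all marked points equal $p\in B^\circ$. They define a section of the locally stable family $\Spec B\to\bA^1$ through the vertex of $C$. The vertex has type $\tau$ by Corollary~\ref{rigid}, so $p$ has type at most $\tau$.

If equality holds, the canonical filtrations form a flat filtration $\cF$ of $B$ by Theorem~\ref{cone}(2). It is $\Gm$-invariant, and $\cF^k/v\cF^k=G_{\ge k}$. So $\cF^k$ vanishes in degrees less than $k$, and its part of degree $k$ maps isomorphically to $G_k$. The sum of these parts is a subalgebra of $B$ isomorphic to $G$. Hence $B=G[v]$ with $p$ at the vertex, contrary to stability.
\end{proof}

\section{Normal forms along arcs}\label{s:arc}

Let $R=\Bbbk[[t]]$ and $K=\Bbbk((t))$. By an \emph{arc} we mean a morphism from $\Spec R$ obtained by completing a morphism from a smooth curve. Fix an arc in $S$ whose closed point lies in $S_{I,\tau}$. Let $x$ be the corresponding marked point and $G$ its graded ring. Assume for notation that $1\in I$. We classify the expansions over this arc by a single vector.

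Write $G=\Bbbk[y_1,\ldots,y_a]/(g_1,\ldots,g_b)$, where the $y_j$ are minimal homogeneous generators of degrees $w_j$, and $g_l$ is homogeneous of degree $d_l$. Choose a graded complement $Q$ to the ideal $(g_l)$ containing $1$ and the $y_j$, and identify $Q$ with $G$. Put
\[
U=\bigoplus_j\bigoplus_{0<k<w_j}Q_k,\qquad
N=\bigoplus_l\bigoplus_{k<d_l}Q_k\ \oplus\ \bigoplus_{i\in I}\bigoplus_j\Bbbk .
\]
Give the three kinds of summands the positive degrees $w_j-k$, $d_l-k$ and $w_j$. For $\delta\in N$, let $s\cdot\delta$ be obtained by multiplying the part of degree $e$ by $s^e$. Consider the graded linear map
\[
\partial\colon U\to N,\qquad(\alpha_j)\mapsto\Big(\big(\textstyle\sum_j\alpha_j\,\partial g_l/\partial y_j\big)_l,\ 0\Big).
\]
Its kernel consists of derivations of negative degree preserving $G_{>0}$. So $\partial$ is injective by Corollary~\ref{rigid}. Fix a graded left inverse $\rho\colon N\to U$.

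Let $O$ be the completed local ring of $X_R$ at $x$. Fix $z_j\in O$ vanishing on $\sigma_1$, whose reductions modulo $t$ lie in $F^{w_j}$ and represent $y_j$. Suppose that $f_j\equiv z_j\bmod t$. Then every element of $O$ is uniquely a series $\sum q_k(f)$ with $q_k\in Q_k\otimes R$: this holds modulo $t$, and lifts by flatness and completeness. In particular,
\begin{equation}\label{rel1}
g_l(f)=\sum_kq_{lk}(f),\qquad q_{lk}\equiv0\bmod t\ \text{ for }k\le d_l .
\end{equation}
The \emph{defect} of $f$ is
\[
\delta(f)=\big((q_{lk})_{k<d_l},\ (\sigma_i^*f_j)\big)\in tN_R,\qquad N_R=N\otimes R.
\]

Now let $\cR$ be an expansion over $(R,s)$ with $s\in tR$, and put $\widehat\cR=\cR\otimes_{\cO_{X_R}}O$. \emph{Coordinates} on $\widehat\cR$ are elements $h_j\in\widehat\cR_{w_j}$ with $\tilde\sigma_1(h_j)=0$ and $u^{w_j}h_j\equiv z_j\bmod t$. Every element of $\widehat\cR_e$ is then uniquely of the form
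\begin{equation}\label{basis}
\sum_{k<e}v^{e-k}q_k(h)+\sum_{k\ge e}u^{k-e}q_k(h),\qquad q_k\in Q_k\otimes R .
\end{equation}
Again this can be checked modulo $t$, where $\cR$ is a fiber product. Expanding $g_l(h)$ gives
\begin{equation}\label{rel2}
g_l(h)=\sum_{k<d_l}v^{d_l-k}q'_{lk}(h)+\sum_{k\ge d_l}u^{k-d_l}q'_{lk}(h).
\end{equation}
Define $\delta(h)=\big((q'_{lk})_{k<d_l},(\tilde\sigma_i(h_j)/v^{w_j})\big)\in N_R$. Multiplying \eqref{rel2} by $u^{d_l}$ shows that
\begin{equation}\label{scaling}
\delta(f)=s\cdot\delta(h)\qquad\text{for } f_j=u^{w_j}h_j .
\end{equation}

We also need coordinates on prebubbles alone. Let $\cG$ be a flat graded deformation of $G$ over $R$, with chosen homogeneous lifts of the $y_j$. Let $B$ be a flat family of pointed prebubbles over an $R$-algebra $R'$, with $B/v=\cG\otimes R'$. Coordinates on $B$ are homogeneous lifts $h_j$ of these generators which vanish at the first point. Then a basis of $Q$ gives a basis of $B$ over $R'[v]$, and \eqref{rel2} with $u=0$ is a presentation of $B$. It defines a defect $\delta(h)\in N\otimes R'$, which determines $B$ and its points.

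In all three situations we call the coordinates \emph{normal} if $\rho$ kills their defect.

\begin{lemma}\label{normalbubble}
Every such $B$ has unique normal coordinates. Their defect is zero if and only if $B$ is trivial.
\end{lemma}

\begin{proof}
Replace $h_j$ by $h_j+v^e\alpha_j(h)$, where $\alpha\in U_e\otimes R'$. The defect is unchanged in degrees less than $e$. In degree $e$ it changes by $\partial_\cG\alpha$, where $\partial_\cG$ is defined like $\partial$ from the relations of $\cG$. The map $\rho\partial_\cG$ is the identity modulo $t$, so it is invertible. Induction on $e$ gives existence and uniqueness. If the defect is zero, then $B$ is trivial. Conversely, the obvious coordinates on a trivial prebubble have defect zero, so they are the normal ones.
\end{proof}

We call this defect the \emph{defect of $B$}. Replacing $v$ by $\lambda v$ multiplies it by $\lambda^{-1}$ in the weighted sense.

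\begin{lemma}\label{normalarc}
There is a unique normal $f$ of the form $f_j=z_j+\alpha_j(z)$ with $\alpha\in U\otimes tR$. Every expansion over $(R,s)$ with $s\in tR$ has normal coordinates $h$ such that $u^{w_j}h_j=f_j$.
\end{lemma}

\begin{proof}
Change $\alpha$ by $t^p\beta$, where $p\ge1$ and $\beta\in U_e$. By \eqref{rel1}, the defect changes modulo $t^{p+1}$ by $t^p$ times the sum of $\partial\beta$ and terms of degree less than $e$. So the induced map on $\rho\delta(f)$ is unipotent. Successive approximation gives the existence and uniqueness of $f$.

For the expansion we solve two conditions together: $\rho\delta(h)=0$, and the series of $u^{w_j}h_j-z_j$ in terms of $z$ has no terms of degree at least $w_j$. Modulo $t$, Lemma~\ref{normalbubble} gives a solution. Given a solution modulo $t^p$, add $t^p(\beta_j^-+\beta_j^+)$ to $h_j$. Here $\beta_j^-$ and $\beta_j^+$ are the two sums in \eqref{basis} for $e=w_j$, with no term $k=0$.

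Since $s\in tR$, only $\beta^+$ affects the second condition modulo $t^{p+1}$, and it can be chosen to satisfy that condition. As in Lemma~\ref{normalbubble}, the effect of $\beta^-\in U$ on $\rho\delta(h)$ is the identity plus a map which raises degrees. So $\beta^-$ can then be chosen to satisfy the first condition. In the limit, $(u^{w_j}h_j)$ has the prescribed form and is normal by \eqref{scaling}. Hence it equals $f$.
\end{proof}

We call $\delta=\delta(f)$ the \emph{defect of the arc}.

\begin{proposition}\label{classify}
\begin{itemize}
\item[(a)] The arc lies in $S_{I,\tau}$ if and only if $\delta=0$.
\item[(b)] Let $0\ne s\in tR$. An expansion over $(R,s)$ exists if and only if $s^{-1}\cdot\delta\in N_R$, and then it is unique. Its special prebubble has defect $s^{-1}\cdot\delta\bmod t$.
\end{itemize}
\end{proposition}

\begin{proof}
If the arc lies in $S_{I,\tau}$, the canonical filtrations form a flat family by Theorem~\ref{cone}(2). Together with the trivial bubble they give an expansion with $s=0$. So $\delta=0$ by Lemma~\ref{normalarc} and \eqref{scaling}.

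Conversely, let $\delta=0$. Then the sections $\sigma_i$, $i\in I$, coincide. Any monomial in $f$ can be rewritten in terms of $Q$ by repeatedly substituting \eqref{rel1}. No substitution lowers the degree, and each one raises it or introduces a factor $t$. So the monomials of degree at least $k$ generate the ideal of series $\sum_{e\ge k}q_e(f)$. These ideals form a flat filtration extending the canonical one. Since condition (2) of Definition~\ref{expansion} is open, the generic fiber has type $\tau$. This proves (a).

In (b), necessity and the last claim follow from Lemma~\ref{normalarc} and \eqref{scaling}. Since $u$ is a nonzerodivisor, $\widehat\cR$ must be the $O[u]$-subalgebra of $O[u^{\pm1}]$ generated by $v=s/u$ and $h_j=f_j/u^{w_j}$. Away from $x$, the element $u$ is invertible in $\cR$. This proves uniqueness.

For existence, define $\widehat\cR$ to be this subalgebra. By hypothesis, dividing \eqref{rel1} by $u^{d_l}$ gives relations \eqref{rel2} with coefficients in $R$. Substituting such a relation introduces a factor $t$, $u$ or $v$, so repeated substitution converges. Hence every element has an expression \eqref{basis}, which is unique because series in $O$ are unique.

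Thus $\widehat\cR$ has no $t$-torsion, and $\widehat\cR/t$ is the fiber product of the completed Rees algebra of $F$ and a prebubble. It follows that $\widehat\cR$ is flat over $\Lambda$. For $k>0$ the ideals $u^k\widehat\cR_k$ have finite colength in $O$, so they define an algebra $\cR$ on $X_R$. The sections extend because $\sigma_i^*f_j\in s^{w_j}R$.
\end{proof}

\section{Universal stable tree}\label{s:tree}

Only finitely many complexities occur in the family $X\to S$, by Lemma~\ref{open}(a). Suppose that $(|I|,\tau)$ is the largest one and is not the complexity of a simple cluster. Then $S_{I,\tau}$ is closed by Theorem~\ref{cone}(2). No section $\sigma_i$ with $i\notin I$ passes through the corresponding cluster, so all $n$ sections lift to any expanded family.

Let $\fE^{\mathrm{st}}\subseteq\fE^+$ consist of the points of the following two kinds:
\begin{itemize}
\item[(i)] $s\ne0$, and the image in $S$ is outside $S_{I,\tau}$;
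\item[(ii)] $s=0$, and the pointed bubble is stable.
\end{itemize}
The group $\Gm$ acts on expansions by rescaling $v$ and $s$. This does not change $Y$ or its sections.

\begin{proposition}\label{step}
The set $\fE^{\mathrm{st}}$ is open in $\fE^+$. The reduced stack $S'=[\fE^{\mathrm{st}}/\Gm]$ is Deligne--Mumford and proper over $S$, and it has a relatively ample line bundle. The morphism $S'\to S$ is an isomorphism over $S\setminus S_{I,\tau}$.
\end{proposition}

\begin{proof}
The complement of $\fE^{\mathrm{st}}$ is constructible by Lemma~\ref{open}(a). Consider an arc generically contained in it. Its image in $S$ lies in $S_{I,\tau}$, so we may assume that $s\in tR$. If $s\ne0$, the special bubble has defect zero by Proposition~\ref{classify}. If $s=0$, the same is true because the generic bubble is trivial. So the complement is closed.

By Lemma~\ref{normalbubble}, the automorphism group of a pointed bubble is the stabilizer of its defect in $\Gm$. This is finite for a stable bubble, so $S'$ is Deligne--Mumford. The last assertion is clear.

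Since $S'$ is of finite type, it suffices to check the valuative criteria on arcs. Take an arc in $S$ and a lift of its generic point to $S'$. We may assume that the closed point lies in $S_{I,\tau}$.

If the lift is of kind (i), then $0\ne\delta\in tN_R$ by Proposition~\ref{classify}(a). After a ramified base change there is $s\in tR$, unique up to a unit, with
\[
s^{-1}\cdot\delta\in N_R\setminus tN_R .
\]
By Proposition~\ref{classify}(b) and Lemma~\ref{qgor}, these are exactly the values of $s$ for which an expansion with stable special fiber exists. That expansion is unique.

If the lift is of kind (ii), the canonical filtrations form a flat filtration over $R$, with graded ring $\cG$. Any extension must use this filtration, since flat limits are unique. The generic bubble has a defect $0\ne\delta'\in N\otimes K$. After a ramified base change we can rescale $v$, uniquely up to a unit, so that $\delta'\in N_R\setminus tN_R$. Then \eqref{rel2} with $u=0$ defines a pointed algebra over $R[v]$. It is spanned by a basis of $Q$ by Nakayama's lemma, and this basis is independent over $K[v]$. So the algebra is flat. Its special fiber is a stable bubble by Lemmas~\ref{qgor} and~\ref{normalbubble}. By Lemma~\ref{normalbubble}, every stable extension arises in this way. Thus $S'\to S$ is separated and proper.

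Finally, the defect maps the fiber of $S'$ over a point of $S_{I,\tau}$ to the weighted projective stack $[(N\setminus\{0\})/\Gm]$. This map is proper and injective, hence finite on coarse spaces. The pullback of $\cO(1)$ is the restriction of a line bundle associated to the torsor $\fE^{\mathrm{st}}\to S'$. That line bundle is therefore relatively ample.
\end{proof}

\begin{definition}\label{family}
A \emph{stable expansion} over a reduced $S$-scheme $T$ is a $\Gm$-torsor over $T$ with an equivariant expansion whose fibers are all of kind (i) or (ii). Given a projective locally stable family $X\to S$, a \emph{family of stable $n$-pointed trees} over $T$ consists of $n$ sections of $X_T$ and a finite sequence of stable expansions, ending when all clusters are simple. Each expansion is taken over the preceding expanded family, for a pair $(I,\tau)$ of largest complexity in it. Ties are broken by a fixed order on the sets $I$.
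\end{definition}

\begin{proof}[Proof of Theorem~\ref{main}]
Start with the pullback of $X$ to $X_S^n$ and its tautological sections. If some cluster is not simple, apply Proposition~\ref{step} and replace the family by the expanded family over $S'$. This is again projective and locally stable, by Lemma~\ref{qgor}.

By Lemma~\ref{drop}, the step removes all clusters with labels $I$ and type $\tau$, and creates only clusters of smaller complexity. After doing this for all $I$ of the same size, the largest complexity has dropped. Complexities are well-ordered, so the process stops. Call the final base $X[n]$.

It is proper over $S$, and its family has only simple clusters. Over a scheme which misses $S_{I,\tau}$, the only stable expansion is the trivial one with $s$ invertible. So $X[n]$ represents the functor of Definition~\ref{family}. Every bubble in a tree is attached at a cluster of smaller complexity than its parent. Hence listing the bubbles by decreasing complexity identifies stable trees with points of $X[n]$. This proves (1).

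Two sets $I$ with the same complexity concern different points in every fiber where both occur, and the expansion for one is an isomorphism near the other. So the result of these steps is the reduced fiber product of the individual stacks $S'$. It does not depend on their order, which gives the $S_n$-action. The rest of (2) follows from Proposition~\ref{step}.

For (3), we recover a tree from its pointed variety, starting at $X_b$. There are finitely many ways to distribute the components among the bubbles. Consider a bubble $B$ whose cone $G$ is already known. Its components form a modification of $\Proj B$ over finitely many points of $B^\circ$. Since $B^\circ$ is $S_2$, they determine its coordinate ring. Since $G$ is reduced, $B$ is the Rees algebra of the filtration by pole order along the components of $\Proj G$, with weights determined by $G$.

The isomorphism $B/v\cong G$ is then determined up to a graded automorphism of $G$ acting trivially on $\Proj G$. Such an automorphism acts on each component of $C$ through $\Gm$. As $C$ is $S_2$ and $d\ge2$, the scheme $\Proj G$ is connected. So the scalars on different components agree up to roots of unity of bounded order. A common scalar does not change the isomorphism class of the bubble, and finitely many choices remain. The automorphisms of the pointed variety which preserve all choices form a subgroup of finite index. They are automorphisms of the tree, so there are finitely many.

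For (4), all cones are affine spaces. So $U=0$ and $\delta=(\sigma_i^*f_j)$, $i\in I\setminus\{1\}$, where the $f_j$ are relative local coordinates centered at $\sigma_1$. We claim inductively that the base is smooth, and that near each point these functions, taken for all clusters, form part of a coordinate system together with equations of the earlier exceptional divisors. If so, $S_{I,\tau}$ is smooth and is the strict transform of the $I$-diagonal. Let $\widetilde S$ be its blow up.

For any expansion, multiplication by $u$ identifies the kernel of $\tilde\sigma_1$ on $\cR_1$ with the ideal of $\sigma_1$, as one checks on fibers. So $h$ is defined over any base, and \eqref{scaling} gives a morphism $S'\to\widetilde S$. It is proper and bijective, and $S'$ is reduced with trivial stabilizers. By Zariski's Main Theorem it is an isomorphism. Near the new marked points the family has coordinates $f_j/s$, so the claim persists in the usual charts of $\widetilde S$. Thus $X[n]$ is obtained by blowing up the strict transforms of the diagonals in order of increasing dimension. This is the Fulton--MacPherson space \cite[Theorem~1.3]{Li09}.
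\end{proof}

\begin{proof}[Proof of Theorem~\ref{ksba}]
The stack $\overline{\mathcal M}_{d,\gamma}$ is proper and Deligne--Mumford, with projective coarse moduli space \cite{Kol23,Fuj18}. Apply Theorem~\ref{main} to its universal family. A power of the relatively ample line bundle descends to the coarse moduli space, which is therefore projective.
\end{proof}

\section{Points in general linear position}\label{s:proj}

Let $W$ be a complex projective variety with a sufficiently ample line bundle $H$. A \emph{stable map} is a morphism $V\to W$ from a projective slc variety such that $K_V+H|_V$ is ample. Stable maps of fixed dimension and volume form a proper Deligne--Mumford stack with projective coarse moduli space \cite{Ale96,DR19}.

\begin{proof}[Proof of Theorem~\ref{embedded}]
For an ordered set $J$ of $\ell+2$ labels, let $\psi_J\colon V\to\bP^\ell$ be the linear embedding which sends these points to the standard frame. The product of the $\psi_J$ is a stable map to $W=\prod_J\bP^\ell$, for a sufficiently ample $S_n$-invariant $H$. Finitely many volumes occur. Let $S$ be the reduced stack of stable maps with these volumes, and let $X\to S$ be its universal family.

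The morphism $\mathbf B_{\chi,n}\to X[n]$ is a locally closed embedding. Indeed, it is an open condition that $V$ is smooth, that one factor embeds it with Hilbert polynomial $\chi$, and that the marked points are in general linear position. It is then a closed condition that every factor equals the corresponding $\psi_J$. The closure of $\mathbf B_{\chi,n}$ has the required properties by Theorem~\ref{main}. The group $S_n$ acts by permuting the labels and the factors of $W$.
\end{proof}

We end with the case $V=\bP^d$. Let $a_1,\ldots,a_n\in\bP^d(K)$ be in general linear position. The closure of $\bP^d_K$ in $W\times\Spec R$ is the Mustafin join of the stable lattices. For $d=2$, the following is \cite[Theorem~6.9]{ST22}.

\begin{proposition}
For every $d$, the Mustafin join of the stable lattices is smooth over $R$ along the $n$ sections, and these are disjoint.
\end{proposition}

\begin{proof}
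Any two labels lie in a common frame, so the sections are disjoint. Write $a_i=[e_i]$. The factor of a frame $J$ is $\bP(L_J)$, where $L_J=\sum_{j\in J}Rk_je_j$ and $\sum_{j\in J}k_je_j=0$ is a nontrivial relation. Scale every $L_J$ so that $e_1$ is a primitive vector in it.

As in the proof of \cite[Corollary~6.8]{ST22}, frames with $1\notin J$ can be discarded near the first section. Omit one label of $J$ and write $e_1=\sum r_jk_je_j$ with $r_j\in R$. The vectors $r_jk_je_j$ span a lattice $L_{J'}\subseteq L_J$ with $1\in J'$. Since $e_1$ is primitive in both, the map $\bP(L_{J'})\dashrightarrow\bP(L_J)$ is regular along the first section.

For a $d$-element set $A\subseteq\{2,\ldots,n\}$, let $\phi_A$ be the linear form with $\phi_A(e_1)=1$ which vanishes on $e_j$ for $j\in A$. If $1\in J$, the forms $\phi_A$ with $A\subseteq J\setminus\{1\}$ are a basis of $L_J^\vee$. So the local ring of the join at the limit of $a_1$ is a localization of
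\[
R\big[\phi_A/\phi_{A'}\ \big|\ |A\cup A'|=d+1\big],
\]
in which all these ratios are units. Any two sets $A$ are connected by a chain of such pairs. Hence it is also a localization of $R[\phi_A/\phi_{A_0}-1\mid A]$, for a fixed $A_0$. These generators are $K$-linear forms on the affine chart $\phi_{A_0}\ne0$ with origin $a_1$. They span a free $R$-module of rank $d$, so they generate a polynomial ring.
\end{proof}

The stable limit of the map $\bP^d_K\to W$ agrees with the Mustafin join wherever the latter is smooth over $R$, by uniqueness of relative log canonical models. So for $\bP^d$ the frames alone keep the marked points smooth and distinct, and no bubbles occur in Theorem~\ref{embedded}.

\end{document}
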